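# Gapped phases of fermionic and spin chains: complete classification and stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider infinite fermionic or spin chains with finite-range interactions and a finite on-site symmetry group, possibly containing antiunitary elements. We prove that two Hamiltonians with unique gapped ground states are joined by a uniformly gapped path of symmetric finite-range Hamiltonians if and only if their half-chain indices agree. No ancillas are added. In particular, the $\mathbb Z_2$-index of Bourne and Schulz-Baldes is complete, and with time reversal $T^2=1$ there are exactly eight phases. We also prove that the gap of a periodic chain with a unique periodic ground state survives every small short-range perturbation, with no frustration-freeness assumption. Both results follow from a normal form: every gapped chain is joined by a gapped straight line to a commuting-projector Hamiltonian.

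## 1. Results

### Setting

Let $\mathsf V$ be a $\mathbb Z_2$-graded Hilbert space of finite dimension $d\ge2$. Let $\mathcal A$ be the graded tensor product over $\mathbb Z$ of copies of $\operatorname{End}\mathsf V$, with parity automorphism $\Theta$ and subalgebras $\mathcal A_X$, $X\subset\mathbb Z$. This is a spin chain if $\mathsf V$ is even, and the CAR algebra if $\mathsf V$ is a Fock space.

Let $G$ be a finite group of linear or antilinear $*$-automorphisms of $\operatorname{End}\mathsf V$, containing $\Theta$ as a central element. It acts sitewise on $\mathcal A$. "Invariant" means $G$-invariant, so invariant objects are even.

A *Hamiltonian* is a family $H=(h_x)$ of even self-adjoint $h_x\in\mathcal A_{[x,x+R]}$ with $\|h_x\|\le J$. Write $[H,A]=\sum_x[h_x,A]$. A state $\omega$ is a *ground state* if $\omega(A^*[H,A])\ge0$ for all local $A$. It is *$\gamma$-gapped*, for $\gamma>0$, if

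$$\omega(A^*[H,A])\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big).\tag{1}$$

Equivalently, its GNS Hamiltonian is nonnegative, has one-dimensional kernel, and has no spectrum in $(0,\gamma)$. Such a state is pure.

Let $\mathcal G$ be the set of Hamiltonians with invariant terms that have exactly one ground state, this state being gapped. A *gapped path* is a path in $\mathcal G$ with common $R,J,\gamma$, along which every $h_x$ is continuous.

For an invariant gapped state with GNS representation $\pi$, put $\mathcal M_X=\pi(\mathcal A_X)''$. The *index* is the class of $\mathcal M_{\ge0}$ in a finite abelian group $\mathrm{Br}(G)$, recalled in Section 2. It is the index of Ogata [O2] and Bourne–Ogata [BO], written with $\Theta$ included in the group.

To describe perturbations, put

$$\|A\|_{k,p}=\|A\|+\sup_{r\ge0}\,(1+r)^p\operatorname{dist}(A,\mathcal A_{[k-r,k+r]}).$$

We call $A$ *almost local* if all these norms are finite. An *interaction* is a family $\Phi=(\Phi_k)$ of even self-adjoint elements with $|\Phi|_p:=\sup_k\|\Phi_k\|_{k,p}<\infty$ for all $p$.

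### Main theorems

**Theorem A (classification).** *Two Hamiltonians in $\mathcal G$ are joined by a gapped path if and only if they have the same index. Every element of $\mathrm{Br}(G)$ occurs. The path can be chosen piecewise smooth, with derivatives bounded uniformly in $x$. If both endpoints are periodic, it can be chosen periodic, possibly with a larger period.*

Thus a fermionic chain without further symmetry has exactly two phases, distinguished by the index of [BS]. With a time reversal $T$ it has exactly eight phases if $T^2=1$, and two if $T^2=\Theta$. The phases of a spin chain are in bijection with $H^2(G,U(1))$.

**Theorem B (stability).** *Let $H$ have period $\nu$, and let $\omega$ be an even, $\nu$-periodic, $\gamma$-gapped state of $H$. The following are equivalent, where $m$ is an absolute constant.*

1. *$\omega$ is the only $\nu$-periodic ground state of $H$.*
2. *$\omega$ is the only ground state of $H$.*
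3. *There are $\varepsilon,C>0$ such that, for every interaction $V$ with $|V|_m\le\varepsilon$, $H+V$ has exactly one ground state, and this state is $(\gamma-C|V|_m)$-gapped.*

The perturbation need not be periodic or have any symmetry besides parity. So coexistence of phases is the only way in which the gap of a periodic chain can be unstable.

**Theorem C (normal form).** *Let $\omega$ be an invariant $\gamma$-gapped state of a Hamiltonian $H$. For every $\ell\ge\ell_0(d,R,J,\gamma)$ there are commuting invariant projections $n_k\in\mathcal A_{[k\ell,(k+2)\ell)}$ such that, with $N=(n_k)$,*

$$(1-t)H+tN,\qquad 0<t\le1,$$

*has exactly one ground state, with gap at least $\frac13\min(\gamma,1)$. Moreover $\omega=\varphi\circ\alpha$, where $\varphi$ is the ground state of $N$, and the automorphism $\alpha$ commutes with $G$ and is generated by a time-dependent interaction.*

**Application.** Recent preprints show that the spin-1 antiferromagnetic Heisenberg chain has a unique, uniformly gapped ground state on large even rings [OA], and only one translation-invariant ground state on $\mathbb Z$ [Ta]. Limits of the ring states are translation invariant and satisfy (1). Given these two results, Theorem B shows that the chain has only one ground state, and that *the Haldane gap survives every sufficiently small perturbation*. These preprints are used nowhere else.

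### Previous results

The classification was derived for free fermions and matrix product states in [Ki, FK, CGW, SPC]. Ogata [O1] constructed gapped paths for a class of frustration-free chains. For general gapped chains, indices were defined in [O2, BS, M2, BO], and [O2, BO] prove their invariance along smooth paths.

Completeness was known for equivalence relations on states. Ogata [O3] and Mazhar–Shapiro [MS] use automorphisms that need not be generated by local interactions. Kapustin–Sopenko–Yang [KSY] classified invertible spin states with unitary symmetry, up to ancillas and locally generated automorphisms. De Roeck–Fraas–Carvalho [DFC] proved that gapped ground states of spin chains are short-range entangled.

The combination of [KSY] and [DFC] is the strongest earlier classification I know. It requires ancillas and interactions with infinite tails, and it covers neither fermions nor antiunitary symmetries. Theorem A removes these four restrictions and settles the classification problem for Hamiltonians formulated in [BO, §1.1].

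General gap-stability theorems assume frustration-freeness with a local topological order condition [BHM, MZ, NSY3], or a free-fermion starting point [DS]. I know of no earlier theorem covering arbitrary frustrated chains.

All gaps here are bulk gaps in the sense of (1). We do not treat continuous symmetry groups or paths with a prescribed period.

## 2. Graded factors and the index

A *graded factor* is a type I graded von Neumann algebra whose even central elements are scalars. There are two kinds (see [BO, §2]):

- *Even type:* $B(\mathcal K)$, with $\mathcal K$ graded.
- *Odd type:* $B(\mathcal K)\otimes\mathrm{Cl}_1$, with $B(\mathcal K)$ even and $\mathrm{Cl}_1$ generated by an odd self-adjoint unitary $b$.

If two graded factors commute in the graded sense, their products generate the graded tensor product, which we write $XY$. Types add modulo 2. A *rank-one projection* of $X$ is a nonzero even projection $f$ with $fXf=\mathbb Cf$.

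Densities refer to $\operatorname{Tr}$ on $B(\mathcal K)$ and the normalized trace on $\mathrm{Cl}_1$. Suppose $X,Y$ have the same type and carry even positive functionals with densities $\rho,\rho'$. The product functional then has density

$$\rho\rho'\ \text{ (even type)},\qquad \tfrac12\rho\rho'\ \text{ (odd type)}.\tag{2}$$

A *$G$-factor* is a graded factor with a $G$-action in which $\Theta$ acts as the grading, and each $g$ is linear or antilinear as on $\mathcal A$. Its *class* $[X]$ consists of its type and the following data.

- In even type: the cohomology class of the projective representation of $G$ on $\mathcal K$.
- In odd type: the signs in $g(b)=\pm b$, and the cohomology class of the projective representation of $G/\langle\Theta\rangle$ on $\mathcal K$.

Antilinear elements are represented antiunitarily and act on $U(1)$ by conjugation. The finite set of classes is $\mathrm{Br}(G)$.

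Two $G$-factors have the same class exactly when both are isomorphic to corners of one $G$-factor by invariant projections: rephase the two representations and take their direct sum. Hence $[XY]=[X]+[Y]$ defines an addition, with $0=[\mathbb C]$. In particular, *a $G$-factor with an invariant rank-one projection has class $0$.*

Every class has a finite-dimensional representative $X$. Let $X^\circ$ be its graded commutant on $L^2(X)$. Then $XX^\circ=B(L^2(X))$ has the invariant vector $1$, so $[X^\circ]=-[X]$. Thus $\mathrm{Br}(G)$ is a group.

The next lemma makes ancillas unnecessary.

**Lemma 1.** *Given $n$, the following holds for all sufficiently long intervals $I$ and all finite-dimensional $G$-factors $X$. Suppose $X\hat\otimes\mathcal A_I=B(\mathcal W)$, with $G$ implemented by a projective representation $U$. Then every projective representation $\mathcal K$ with the same cocycle and $\dim\mathcal K\le n$ embeds isometrically in $\mathcal W$.*

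*Proof.* Let $G_0$ be the subgroup of linear elements. For $g\in G_0\setminus\{1\}$, the normalized trace of $g$ as an operator on $\operatorname{End}\mathsf V$ has modulus at most some $\theta<1$. Its normalized trace on $B(\mathcal W)$ is therefore

$$|\operatorname{Tr}U_g|^2/(\dim\mathcal W)^2\le\theta^{|I|}.$$

By character orthogonality, each irreducible projective representation of $G_0$ with this cocycle has multiplicity at least $d^{|I|}(1-|G|\theta^{|I|/2})/|G|$ in $\mathcal W$. So an injective $G_0$-intertwiner exists for long $I$.

If $G\ne G_0$, the $G$-intertwiners are a real form of the space of $G_0$-intertwiners. A nonzero minor cannot vanish identically on a real form, so some $G$-intertwiner is injective. Take its polar part. ∎

**Charges.** Let $f,f'$ be invariant rank-one projections in a finite-dimensional $G$-factor $D$. The line $f'Df$ is a one-dimensional semilinear representation of $G$. Denote its class by $c(f',f)$, an element of the finite group $H^1(G,U(1))$. Then $c(f'',f)=c(f'',f')c(f',f)$, and $c$ is multiplicative under graded tensor products. We use two facts.

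**(C1)** If $c(f',f)=1$, one representation implementing $G$ fixes a unit vector in each of the two ranges. Rotating in their real span joins $f$ to $f'$ through invariant rank-one projections, with bounded speed.

**(C2)** If $D=X\hat\otimes\mathcal A_I$ has class $0$ and $I$ is long enough, then $D$ has invariant rank-one projections, and $c(\cdot,f)$ takes every value. To see this, take $U$ with trivial cocycle and apply Lemma 1, with $\mathcal K=\mathbb C$, to $\chi U$ for every 1-cocycle $\chi$.

## 3. Decoupling of half-chains

In Sections 3 and 4, $\omega$ is an invariant $\gamma$-gapped state with GNS data $(\mathcal H,\Omega)$. We also write $H$ for the GNS Hamiltonian and $\tau_t$ for the dynamics, and we normalize $\omega(h_x)=0$. Constants depend only on $d,R,J,\gamma$. The symbol $\approx$ means equality up to $Ce^{-cr}$, where $r$ is large.

For a finite interval $I$, let $\Sigma_n$ consist of the $n$ sites on either side of each of its two boundary cuts. Let $f$ be the centered Gaussian density of variance $r$. For even self-adjoint $X\in\mathcal A_{\Sigma_{4r}}$ with $\|X\|\le Cr$, there is an even contraction $Q\in\mathcal A_{\Sigma_{5r}}$ with

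$$Q\approx\int f(t)\,e^{itH}e^{-it(H+X)}\,dt.\tag{3}$$

Indeed, the unitary in the integral solves $u'=-i\tau_t(X)u$. Use the Lieb–Robinson bound [NSY1, NSY2] for $|t|\le cr$, and the Gaussian tail otherwise. The gap gives $\int f(t)e^{itH}dt\approx|\Omega\rangle\langle\Omega|$. So for unit vectors $\xi$,

$$\|Q\xi-\langle\Omega,\xi\rangle\Omega\|\le\sqrt r\,\|(H+X)\xi\|+Ce^{-cr}.\tag{4}$$

The following is Hastings' area-law argument [H]. We include it because we need it uniformly and for fermions.

**Lemma 2.** *The density matrix of every finite interval satisfies $\operatorname{Tr}\rho_I^2\ge c$.*

*Proof.* Let $I=[a,b]$ with $|I|\ge10r$. Let $H_1$ and $H_2$ be the sums of the terms supported in $[a+2r,b-2r]$ and $[a-2r,b+2r]$ respectively. The commutator $[H,H_j]$ has bounded norm and is supported near the ends of the respective interval. Hence

$$\int f(t)\tau_t(H_j)\,dt\approx\tilde H_j:=H_j+Y_j,$$

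where $Y_j$ is even, self-adjoint, of norm $O(\sqrt r)$, and supported within $r+2R$ of those ends. Since $H_j\Omega\perp\Omega$ and $\|H_j\Omega\|\le\gamma^{-1}\|[H,H_j]\|$, we get $\tilde H_j\Omega\approx0$.

Factor $\mathcal H$ according to $\mathcal A_I$ and its commutant. Then $\tilde H_1$ acts on the first factor and $H-\tilde H_2$ on the second. Their sum is $H+X$, where $X=\tilde H_1-\tilde H_2$ is admissible in (3). Let $\sigma$ be the product of the two marginals of $\Omega$. Then $\operatorname{Tr}\sigma(H+X)^2\approx0$ and $\langle\Omega,\sigma\Omega\rangle=\operatorname{Tr}\rho_I^3$. Applying (4) to $\Omega$ and to the eigenvectors of $\sigma$ gives

$$\omega(Q^*Q)\approx1,\qquad\operatorname{Tr}\sigma Q^*Q\le2\operatorname{Tr}\rho_I^2+Ce^{-cr}.$$

Put $n=5r$. Being even, $\sigma$ restricts on $\Sigma_n$ to the graded product of the restrictions of $\omega$ to $\Sigma_n\cap I$ and $\Sigma_n\setminus I$. If $\operatorname{Tr}\rho_I^2\le e^{-r}$ and $n\ge n_0$, monotonicity of relative entropy therefore yields

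$$S(\Sigma_n)\le S(\Sigma_n\cap I)+S(\Sigma_n\setminus I)-c_1n,\tag{5}$$

where $S$ is the entropy of $\omega$. We take $n_0$ divisible by 5.

Choose an integer $q>4\log d/c_1$ and put $n_*=2^qn_0$. We may assume $|I|\ge3n_*$. Let $I_j=[a+j,b-j]$, and let $s(j,n)$ be the entropy of $[a+j,a+j+n)\cup(b-j-n,b-j]$.

Suppose $\operatorname{Tr}\rho_{I_j}^2\le e^{-n_*}$ for all $0\le j\le n_*$. Applied to $I_{j+n}$, inequality (5) reads

$$s(j,2n)\le s(j,n)+s(j+n,n)-c_1n.$$

After $q$ doublings, $s(0,n_*)\le n_*(2\log d-c_1q/2)<0$, which is absurd. So for some $j\le n_*$,

$$\operatorname{Tr}\rho_I^2\ge d^{-2j}\operatorname{Tr}\rho_{I_j}^2\ge(ed^2)^{-n_*}.\qquad∎$$

For spins, the following estimate is due to [DFC], with a different proof. The type I property is due to Matsui [M1, M2].

**Proposition 3.** *Let $B$ be an interval of length $\ell$. Let $\omega_\pm$ and $\mathcal M_\pm$ be the states and von Neumann algebras of the half-lines on either side of $B$. Then $\mathcal M_\pm$ are graded factors of the same type, and on $\mathcal M_-\mathcal M_+$,*

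$$\|\omega-\omega_-\hat\otimes\omega_+\|\le\epsilon_\ell:=Ce^{-c\ell}.\tag{6}$$

*Proof.* Let $A$ be a local contraction supported outside $B$, and put $r=\lfloor\ell/10\rfloor$. Let $I$ start in the middle of $B$ and end far to the right of the support of $A$.

Take two graded copies of the chain, with Hamiltonian $\mathbf H=H^{(1)}+H^{(2)}$ and gapped ground vector $\Psi=\Omega\otimes\Omega$. The copies of $\mathcal A_I$ act on $\mathsf V_I\otimes\mathsf V_I$ by $a^{(1)}=a\otimes1$ and $a^{(2)}=\Gamma^{|a|}\otimes a$, where $\Gamma$ is the grading operator. The even unitary

$$S(v\otimes w)=(-1)^{|w|(1+|v|)}\,w\otimes v$$

satisfies $Sa^{(1)}S^*=a^{(2)}$ and $Sa^{(2)}S^*=\Theta(a)^{(1)}$. Thus $S^*\mathbf HS=\mathbf H+X$, with $X$ of bounded norm and supported at the two cuts.

The ground vector of $\mathbf H+X$ is $\Psi'=S^*\Psi$, and $z:=\langle\Psi,\Psi'\rangle=\operatorname{Tr}\rho_I^2\ge c$. Both operators are gapped, so (3) gives $Q\Psi'\approx z\Psi$ and $Q^*\Psi\approx z\Psi'$. Since $Q$ commutes with $A^{(1)}$,

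$$z\,\omega(A)\approx\langle\Psi,A^{(1)}Q\Psi'\rangle=\langle Q^*\Psi,A^{(1)}\Psi'\rangle\approx z\langle\Psi',A^{(1)}\Psi'\rangle=z\,(\omega_-\hat\otimes\omega_+)(A).$$

This proves (6) on $\mathcal A_{B^c}$.

Even central elements of $\mathcal M_\pm$ commute with $\mathcal A$, so they are scalars. In particular $\omega$ has full central support in $\mathcal M_\pm$. Let $\mathcal N$ be the GNS von Neumann algebra of $\omega_-\hat\otimes\omega_+$. Slicing with $\omega_+$ gives a normal conditional expectation $E:\mathcal N\to\mathcal M_-$.

For large $\ell$, the two states in (6) are not disjoint. Hence $\mathcal N$ has an even central projection $e$ with $e\mathcal N\cong\mathcal M_{B^c}$. This is a type I factor, being the graded commutant of the matrix algebra $\mathcal A_B$. The element $E(e)$ is even, central and nonzero, so it is a positive scalar. Thus $\mathcal M_-$ is the range of a normal conditional expectation on a type I factor, and is type I by Tomiyama's theorem [To]. The same holds for every half-line.

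The two types agree because $\mathcal M_-\mathcal M_+=\mathcal M_{B^c}$. The product state is therefore normal, and Kaplansky density extends (6). ∎

We record that

$$[\mathcal M_{<x}]=-[\mathcal M_{\ge x}],\qquad[\mathcal M_{\ge x}]=[\mathcal A_{[x,y)}]+[\mathcal M_{\ge y}].\tag{7}$$

## 4. Dimer systems

Partition $\mathbb Z$ into intervals of length $\ell$, and regard these blocks as sites $k$. A *dimer system* consists of:

- invariant projections $p_k\in\mathcal A_k$;
- factorizations $p_k\mathcal A_kp_k=\mathcal L_k\mathcal R_k$ into invariant graded factors;
- invariant rank-one projections $e_k\in\mathcal R_k\mathcal L_{k+1}$.

This is a graded version of the fixed-point states of [CGW, SPC]. The $e_k$ commute. Put $n_k=1-e_k$ and $N=(n_k)$.

The projection $E_{a,b}=e_a\cdots e_{b-1}$ has rank one in $\mathcal D_{a,b}=\mathcal R_a\mathcal A_{(a,b)}\mathcal L_b$. Hence

$$E_{a,b}AE_{a,b}=\varphi(A)E_{a,b},\qquad A\in\mathcal A_{(a,b)},\tag{8}$$

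defines a state $\varphi$, the *dimer state*. It is the only state with all $\varphi(n_k)=0$, so it is pure and invariant. In its GNS space, $\sum_k n_k$ has integer spectrum and kernel $\mathbb C\Omega_\varphi$.

**(D)** *A state vanishing on all $n_k$ with $k\notin[a,b)$ is a mixture of vector states from $\mathcal H_{a,b}:=\mathcal D_{a,b}\Omega_\varphi$.*

Indeed, for $a'<a$ and $b'>b$, the projection $F=E_{a',a}E_{b,b'}$ satisfies $F\mathcal D_{a',b'}F=F\mathcal D_{a,b}$. So the state is determined by its restriction to $\mathcal D_{a,b}$, and these mixtures realize every such restriction.

**Proposition 4.** *For every sufficiently large $\ell$ there is a dimer system with*

$$\omega(n_k)\le Ce^{-c\ell},\qquad[\mathcal L_k]=-[\mathcal M_{<k}],\qquad[\mathcal R_k]=-[\mathcal M_{>k}].$$

*It is $\ell$-periodic if $\omega$ is.*

*Proof.* Fix a block $B$, and let $\rho_\pm$ be the densities of $\omega_\pm$. Put $\delta=2\sqrt{\epsilon_\ell}$. Let $s_\pm=1_{[\delta,1]}(\rho_\pm)$ and $s=s_-s_+$. These projections are invariant and of finite rank.

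*Step 1: truncation.* Apply (6) to an interval of length $r$ with the same left end as $B$. Outside this interval, the density of $\omega$ has support $\Pi$ of rank at most $d^r$. The product density $\sigma'$ satisfies $\operatorname{Tr}\sigma'(1-\Pi)\le\epsilon_r$. By (2), the positive operator $\sigma'(1-s_-)$ is bounded both by $\sigma'$ and by $\delta$. Splitting its trace along $\Pi$ gives

$$\omega(1-s_-)\le\delta d^r+\epsilon_r.$$

Take $r$ to be a small multiple of $\ell$, and argue likewise for $s_+$. Then $\|\Omega-s\Omega\|\le Ce^{-c\ell}$.

*Step 2: an exact product.* Put $X=s_-\mathcal M_-s_-$ and $Y=s_+\mathcal M_+s_+$. On $XY$, let $\varrho$ be the density of $s\Omega$ and $\sigma$ that of the product state. Then $\|\varrho-\sigma\|_1\le\epsilon_\ell$, and $\sigma\ge2\epsilon_\ell s$ by (2). So $\varrho$ is invertible in $XY$. The invariant vector

$$\xi=\sigma^{1/2}\varrho^{-1/2}s\Omega$$

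has density exactly $\sigma$ on $XY$. The Powers–Størmer inequality gives

$$\|\xi-s\Omega\|^2=\|\sigma^{1/2}-\varrho^{1/2}\|_2^2\le\epsilon_\ell.$$

*Step 3: factorization.* Let $p$ be the support of $\xi$ in $\mathcal A_B$. Up to normalization, $\xi$ is an even purification of $\sigma$ by $p\mathcal A_Bp$. A second even purification, by $X^\circ Y^\circ$, is the product of the vectors $(s_-\rho_-)^{1/2}\in L^2(X)$ and $(s_+\rho_+)^{1/2}\in L^2(Y)$.

Both purifications have full Schmidt rank. They therefore differ by a unique unitary between the purifying spaces, which is even by uniqueness. It carries $X^\circ,Y^\circ$ to graded factors with $p\mathcal A_Bp=\mathcal L\mathcal R$, and $\xi$ is pure on $X\mathcal L$ and on $\mathcal RY$.

In the second purification, $X$ and $X^\circ$ each generate $L^2(X)$ from the given vector. So $X\xi=\mathcal L\xi$. Since $\xi$ is separating for $p\mathcal A_Bp$,

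$$\mathcal L=\{y\in p\mathcal A_Bp:\ y\xi\in X\xi\}.$$

Hence $\mathcal L$ is invariant, and so is $\mathcal R$. The supports of $\xi$ are invariant rank-one projections $f^-\in\mathcal M_-\mathcal L$ and $f^+\in\mathcal R\mathcal M_+$. This proves the formulas for the classes.

*Step 4: bonds.* Do this for every block. The invariant vector $\zeta=f_k^-f_{k+1}^+\Omega$ is within $Ce^{-c\ell}$ of $\Omega$. We have

$$p_kp_{k+1}B(\mathcal H)p_kp_{k+1}=(\mathcal M_{<k}\mathcal L_k)(\mathcal R_k\mathcal L_{k+1})(\mathcal R_{k+1}\mathcal M_{>k+1}).$$

The vector $\zeta$ is pure on the two outer factors, hence on the middle one. Let $e_k$ be its support there. Then $\|n_k\Omega\|\le\|\Omega-\zeta\|$. No choices were made, so periodicity is inherited. ∎

## 5. Perturbation theory around a dimer state

Fix a dimer system. In this section sites are blocks, $\Omega=\Omega_\varphi$, and constants are independent of the system and of the block dimension.

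We use the following standard locality estimates, in which $p'$ depends only on $p$. First,

$$\|[\Phi,A]\|_{k,p}\le C_p|\Phi|_{p'}\|A\|_{k,p'}.\tag{9}$$

Second, a termwise continuous family $\Phi(t)$ with bounded norms generates automorphisms through $\partial_t\alpha_t(A)=\alpha_t(i[\Phi(t),A])$, and

$$\|\alpha_t^{\pm1}(A)\|_{k,p}\le C_p\big(1+|t|\sup_u|\Phi(u)|_{p'}\big)^{p'}\|A\|_{k,p'}.\tag{10}$$

Third, termwise convergence of generators with bounded norms implies pointwise convergence of the automorphisms.

Estimate (9) follows by local approximation. The other statements follow from Lieb–Robinson bounds with polynomial decay [NSY1, §3; NSY2]. To see the polynomial growth in (10), note that during a time $(\sup_u|\Phi(u)|_{p'})^{-1}$ an interval of support spreads by at most $r$, up to a relative error $C_pr^{-p}$. Over $n$ such steps it spreads by at most $r$, up to $C_pn(n/r)^p$.

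Call $\Phi$ *stationary* if $\varphi([\Phi,A])=0$ for all almost local $A$. Its GNS generator is then given by $\hat\Phi A\Omega=[\Phi,A]\Omega$, and these vectors form a core. Write $\Phi\succeq\Phi'$ if both are stationary and $\hat\Phi\ge\hat\Phi'$ on this core.

**Lemma 5.** *(a) If $w=w^*$ is almost local and $w\Omega=0$, then*

$$\pm w\le C\|w\|_{k,3}\sum_j(1+|j-k|)^{-2}n_j.$$

*(b) A stationary interaction $W$ defines the same derivation as an interaction $(w_k)$ with $w_k\Omega=0$ and $|w|_p\le C_p|W|_{p'}$. Consequently $\hat W=\sum_k w_k$ as forms, and $\pm W\preceq C|W|_{p_0}N$ for an absolute constant $p_0$.*

*Proof.* (a) Put $F_{-1}=1$, and $F_r=E_{k-r-1,k+r+1}$ for $r\ge0$. By (8), $\|wF_r\|\le2\operatorname{dist}(w,\mathcal A_{[k-r,k+r]})$. The projections $\Delta_r=F_{r-1}-F_r$ are mutually orthogonal, and

$$w=\sum_{r,s\ge0}\Delta_rw\Delta_s,\qquad\|\Delta_rw\Delta_s\|\le C\|w\|_{k,3}(1+\max(r,s))^{-3}.$$

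Schur's test gives $\pm w\le C\|w\|_{k,3}\sum_r(1+r)^{-2}\Delta_r$. Finally $\Delta_r\le n_{k-r-1}+n_{k+r}$.

(b) We regroup terms in the manner of [KS]. The dynamics $\tau$ of $N$ has period $2\pi$. If $\overline{W_k}$ denotes the time average of $W_k$, then

$$W_k=\overline{W_k}+\sum_j\int_0^{2\pi}\Big(1-\frac s{2\pi}\Big)\tau_s(i[W_k,n_j])\,ds.$$

Sum over $k$ and regroup the double sum by $j$. Inside a commutator with an almost local element it converges absolutely. So we may take

$$w_k=\overline{W_k}-\varphi(W_k)+\int_0^{2\pi}\Big(1-\frac s{2\pi}\Big)\tau_s(i[W,n_k])\,ds.$$

Here $\overline{W_k}\Omega=\varphi(W_k)\Omega$ and $[W,n_k]\Omega=\hat Wn_k\Omega=0$. Now use (9), (10) and part (a). ∎

**Lemma 6.** *(a) Let $\sigma,\sigma'$ be even states, with $\sigma$ a ground state of an interaction $W$. For every finite interval $I$,*

$$\sum_{k\in I}(\sigma'-\sigma)(W_k)\ge-C|W|_2.$$

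*(b) If $\Phi\succeq\kappa N$ with $\kappa>0$, then $\varphi$ is the only ground state of $\Phi$.*

*Proof.* (a) Diagonalize $\sigma'$ on $\mathcal A_I$ in a homogeneous basis $v_i$, with eigenvalues $\lambda_i$. Put $A_{ij}=\sqrt{\lambda_i}\,|v_i\rangle\langle v_j|$. The unital map $T(X)=\sum A_{ij}^*XA_{ij}$ equals $\sigma'$ on $\mathcal A_I$ and fixes even elements outside $I$. Therefore

$$0\le\sum_{i,j}\sigma(A_{ij}^*[W,A_{ij}])=\sum_k\sigma(T(W_k)-W_k)=\sum_{k\in I}(\sigma'-\sigma)(W_k)+O(|W|_2).$$

(b) Let $\sigma$ be a ground state. Since $\varphi$ is pure, we may replace $\sigma$ by $\frac12(\sigma+\sigma\circ\Theta)$ and assume it even. Apply (a) to the ground state $\sigma$ of $\Phi$ and to the ground state $\varphi$ of $\Phi-\kappa N$. Adding the two inequalities gives $\sum_k\sigma(n_k)<\infty$.

In the GNS space of $\sigma$, the vectors $\prod_{|k|\ge r}e_k\,\Omega_\sigma$ thus converge to $\Omega_\sigma$. By (D), $\sigma$ is given by a density matrix in the representation of $\varphi$.

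A ground state is annihilated by all energy-lowering time averages of elements of $\mathcal A$ [BR, Prop. 5.3.19]. By normality and irreducibility, this extends to such averages of the operators $|\Omega\rangle\langle\xi|$. So the density matrix is supported on $\ker\hat\Phi=\mathbb C\Omega$. ∎

The next lemma follows the continuation strategy of [BHM, MZ]. The hypothesis $\Phi\succeq\kappa N$ replaces frustration-freeness. It will be essential that $\eta$ is linear in $|V|_{m_0}/\kappa$.

**Lemma 7.** *There are absolute constants $m_0,C$ with the following property. Let $\varphi$ be $\gamma$-gapped for $\Phi$, and let $\Phi\succeq\kappa N$ with $\kappa>0$. Suppose $|V|_{m_0}\le1$ and*

$$\eta:=C\,(1+|\Phi|_{m_0}+\gamma^{-1})^{m_0}\,|V|_{m_0}/\kappa\le\tfrac13.$$

*Then $\alpha(\Phi+V)\succeq(1-\eta)\Phi$, where $\alpha$ is generated by (11) below and acts termwise. Hence $\varphi\circ\alpha$ is the only ground state of $\Phi+V$, and it is $(1-\eta)\gamma$-gapped.*

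*Proof.* We use quasi-adiabatic continuation [HW; BMNS, §2] in the following form. There is a fixed bounded, odd, real function $F$, decaying faster than any power, with this property. Suppose $B$ is bounded and $\hat\Phi+sB$ has a simple lowest eigenvalue with gap at least $\gamma/2$ on an interval of $s$. Then the flow generated by $\int F(\gamma t)\tau_t^{\Phi+sB}(B)\,dt$ transports its ground state along that interval.

Let $\alpha_s$, $0\le s\le1$, be generated by

$$Z_k(s)=\int F(\gamma t)\,\tau_t^{\Phi+sV}(V_k)\,dt,\tag{11}$$

and put $\alpha=\alpha_1$. This definition requires no gap. The interaction $W(s)=\alpha_s(\Phi+sV)-\Phi$ has terms

$$s\alpha_s(V_k)+\int_0^s\alpha_u(i[Z(u),\Phi_k])\,du.$$

By (9) and (10), for a suitable $m_0$,

$$|W(s)|_{p_0}\le C(1+|\Phi|_{m_0}+\gamma^{-1})^{m_0}|V|_{m_0}.\tag{12}$$

First suppose that only finitely many $V_k$ are nonzero. The gap $g(s)$ of $\hat\Phi+s\sum_k V_k$, counted with multiplicity, is then continuous, and $g(0)\ge\gamma$.

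Suppose $g\ge\gamma/2$ on $[0,s]$. Then $\varphi\circ\alpha_s$ is the state of the lowest eigenvector, so $W(s)$ is stationary. Lemma 5 and (12) give

$$\alpha_s(\Phi+sV)\succeq\Phi-\eta\kappa N\succeq(1-\eta)\Phi.$$

Hence $g(s)\ge2\gamma/3$. By continuity, $g$ never reaches $\gamma/2$, and the inequality holds at $s=1$.

For general $V$, truncate to $|k|\le n$ and let $n\to\infty$. The generators (11) converge termwise with bounded norms. So do the transformed interactions. Stationarity and the form inequality therefore pass to the limit. Lemma 6(b) gives uniqueness. ∎

By (11), $\alpha$ commutes with $G$, or with translations, whenever these preserve $\Phi$ and $V$. For antilinear elements this uses that $F$ is odd.

## 6. Proof of Theorem C

Take the dimer system of Proposition 4 at scale $\ell$. We first correct each $n_k$ to a positive operator that annihilates $\Omega_\omega$ exactly.

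Put $a_0=n_k$ and $\lambda_j=2\cdot4^j\ell$. Suppose $a_j$ is a contraction supported on an interval of $\lambda_j$ original sites. Use Proposition 4 at scale $\lambda_j$. The support of $a_j$ lies in two adjacent blocks of that scale. Let $P_j$ be the product of the three bond projections meeting these two blocks, and set

$$a_{j+1}=a_j(1-P_j).$$

This is an invariant contraction supported on $\lambda_{j+1}$ sites, and

$$\|a_{j+1}\Omega_\omega\|\le\|(1-P_j)\Omega_\omega\|\le Ce^{-c\lambda_j}.$$

By (8), $P_ja_j^*a_jP_j$ is a multiple of $P_j$. Therefore

$$\|a_{j+1}-a_j\|=\|a_jP_j\|=\frac{\|a_jP_j\Omega_\omega\|}{\|P_j\Omega_\omega\|}\le2\big(\|a_j\Omega_\omega\|+\|(1-P_j)\Omega_\omega\|\big)\le Ce^{-c4^j\ell}.$$

Let $a=\lim_j a_j$ and $K_k=a^*a$. In units of $\ell$-blocks, we have obtained an invariant interaction with

$$K_k\ge0,\qquad K_k\Omega_\omega=0,\qquad|K-N|_p\le C_pe^{-c\ell}\ \text{ for all }p.\tag{13}$$

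In particular, $\omega$ is a ground state of $K$.

For large $\ell$, apply Lemma 7 with $\Phi=N$, $V=K-N$ and $\gamma=\kappa=1$. It gives an automorphism $\alpha$ commuting with $G$ such that $\alpha(K)\succeq\frac23N$. The only ground state of $K$ is $\varphi\circ\alpha$, so

$$\omega=\varphi\circ\alpha.$$

By (13), the bounds (10) for $\alpha$ are uniform in $\ell$.

Group the terms of $H$ by blocks into terms $H_k$, so that $|H|_p\le2J\ell$. For $0<t\le1$ write

$$\alpha\big((1-t)H+tN\big)=\Phi_t+V_t,\qquad\Phi_t=\alpha\big((1-t)H+tK\big),\qquad V_t=t\,\alpha(N-K).$$

The state $\varphi$ is $\gamma$-gapped for $\alpha(H)$. Hence it is $\frac23\min(\gamma,1)$-gapped for $\Phi_t$, and $\Phi_t\succeq\frac23tN$. Also $|\Phi_t|_{m_0}\le C\ell$ and $|V_t|_{m_0}\le Cte^{-c\ell}$.

Apply Lemma 7 to $\Phi_t+V_t$. The factors $t$ cancel, leaving

$$\eta\le C\ell^{m_0}e^{-c\ell}.$$

For large $\ell$ this is at most $1/3$, simultaneously for all $t\in(0,1]$. The ground state is therefore unique, with gap at least $\frac49\min(\gamma,1)$. ∎

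If $\omega$ is $\ell$-periodic, we construct $K_0$ and translate it. Then $\alpha$ commutes with block translations.

## 7. Proof of Theorem A

By Lemma 6(b), every dimer Hamiltonian lies in $\mathcal G$, with gap at least 1. The same holds along the segment between two dimer Hamiltonians with the same dimer state, since every point of the segment dominates half of one endpoint.

### The index is constant along gapped paths

By uniqueness, the ground state is weak-$*$ continuous along a gapped path. Using the common constants of the path, choose $\ell$ so that the errors in Propositions 3 and 4 are below $1/20$.

Let $\omega$ be one state on the path, and take its dimer system. Nearby states $\omega'$ satisfy $\omega'(E_{0,2})>3/4$. In the representation of $\omega'$, put

$$X=\mathcal M'_{<0}\mathcal L_0,\qquad Y=\mathcal R_2\mathcal M'_{>2}.$$

Since $E_{0,2}$ has rank one in $\mathcal D_{0,2}$, the vector $E_{0,2}\Omega'$ is pure on $XY$. Its support there is a rank-one projection $f$ with $\omega'(f)>3/4$.

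By (6), the product of the restrictions of $\omega'$ to $X$ and $Y$ gives $f$ a weight above $1/2$. By (2), $X$ must have even type, and the density of $\omega'$ on $X$ has an eigenvalue above $1/2$. This eigenvalue is simple, so its projection is invariant and of rank one. Thus $[X]=0$, that is,

$$[\mathcal M'_{<0}]=-[\mathcal L_0]=[\mathcal M_{<0}].$$

The index is locally constant, hence constant.

### Equal indices give a path

Let $H,H'\in\mathcal G$ have the same index. By Theorem C, it suffices to join their dimer Hamiltonians $N,N'$, taken at a common scale $\ell$.

Fix a large integer $\lambda$. At block $j\lambda$, let $\mathcal L^{(j)},\mathcal R^{(j)}$ be the factors of $N$ if $j$ is even, and those of $N'$ if $j$ is odd. Set

$$D_j=\mathcal R^{(j)}\mathcal A_{(j\lambda,(j+1)\lambda)}\mathcal L^{(j+1)}.$$

By Proposition 4 and (7), $[D_j]$ is plus or minus the difference of the two indices. So $[D_j]=0$, and (C2) supplies invariant rank-one projections $f_j\in D_j$ of every charge.

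Let $F_j$ be the projection $E_{(j-1)\lambda,(j+1)\lambda}$ of $N$ if $j$ is odd, and that of $N'$ if $j$ is even. Both $F_j$ and $f_{j-1}f_j$ are invariant rank-one projections in

$$\mathcal R^{(j-1)}\mathcal A_{((j-1)\lambda,(j+1)\lambda)}\mathcal L^{(j+1)}.\tag{14}$$

Replacing $f_j$ by $\tilde f_j$ multiplies $c(f_{j-1}f_j,F_j)$ by $c(\tilde f_j,f_j)$, and likewise for $f_{j-1}$. Fix $f_0$ and choose $f_{\pm1},f_{\pm2},\dots$ successively so that

$$c(f_{j-1}f_j,F_j)=1\quad\text{for every }j.$$

This pushes all charge to infinity, as in [KSY].

For $j$ of one parity, any family of invariant rank-one projections in the algebras (14) is a dimer system of scale $2\lambda\ell$: absorb the middle algebra into $\mathcal R^{(j-1)}$. We therefore obtain the gapped path

$$N\to\sum_{j\text{ odd}}(1-F_j)\rightsquigarrow\sum_{j\text{ odd}}(1-f_{j-1}f_j)\to\sum_{j\text{ even}}(1-f_{j-1}f_j)\rightsquigarrow\sum_{j\text{ even}}(1-F_j)\to N'.$$

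Each arrow $\to$ is a segment between dimer Hamiltonians with the same state. Each arrow $\rightsquigarrow$ performs the rotations (C1) simultaneously.

If $H,H'$ are periodic, take $\ell$ to be a common period. Fix one projection of each charge in $D_0$ and in $D_1$, and use only their translates. The recursion $f_j\mapsto f_{j+2}$ then permutes a finite set. So $(f_j)$ is periodic, and so is the path.

### Every class occurs

Choose finite-dimensional representatives $X_\beta$ of the finitely many classes. Given $\beta$, let $\beta_0$ be the class of one block, and put

$$\mathcal L_k=X_{\beta-k\beta_0},\qquad\mathcal R_k=\mathcal L_{k+1}^\circ.$$

Then $[\mathcal L_k\hat\otimes\mathcal R_k]=\beta_0$, and the dimensions are bounded independently of $\ell$. For large $\ell$, Lemma 1 realizes $\mathcal L_k\hat\otimes\mathcal R_k$ as an invariant corner of block $k$.

Let $e_k$ project onto $1\in L^2(\mathcal L_{k+1})$. For the resulting dimer state, the corner of $\mathcal M_{\ge0}$ by $\prod_{k\ge0}e_k$ is isomorphic to $\mathcal L_0$. So the index is $\beta$. ∎

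## 8. Proof of Theorem B

The implications $3\Rightarrow2\Rightarrow1$ are trivial. Assume 1.

Apply Theorem C with $G=\{1,\Theta\}$ and $\ell$ a fixed multiple of $\nu$. Then $\omega=\varphi\circ\alpha$, and $\varphi$ is $\gamma$-gapped for the block-translation-invariant interaction $\Phi=\alpha(H)$. Constants may now depend on $H$. We will prove that

$$\Phi\succeq\kappa N\quad\text{for some }\kappa>0.\tag{15}$$

Statement 3 then follows from Lemma 7 applied to $\Phi+\alpha(V)$, since (10) gives $|\alpha(V)|_{m_0}\le C|V|_m$ for an absolute $m$.

The gap says that every excitation costs energy. Inequality (15) says that the cost is proportional to the number of broken bonds. We pass from one to the other by a finite-size criterion in the spirit of Knabe [Kn].

**Lemma 8.** *There is $C_1>0$ such that, for $0\le\mu\le1$ and $L\ge2$, the form inequality $\hat\Phi\ge\mu\hat N$ on $\mathcal H_{0,L}$ implies $\Phi\succeq(\mu-C_1/L)N$.*

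*Proof.* We construct a map that resets the chain to $\varphi$ outside an interval and preserves $\varphi$. Define

$$T_b(A)=(\mathrm{id}\hat\otimes\varphi)(p_bAp_b)+(1-p_b)\,(\mathrm{id}\hat\otimes\varphi)(A).$$

The first slice map refers to $p_b\mathcal Ap_b=(\mathcal A_{<b}\mathcal L_b)\hat\otimes(\mathcal R_b\mathcal A_{>b})$, for which $\varphi$ is a product state. The second refers to $\mathcal A=\mathcal A_{<b}\hat\otimes\mathcal A_{\ge b}$.

The map $T_b$ is unital and completely positive. It preserves $\varphi$ and maps each interval algebra into itself. It is the identity on $\mathcal A_{<b}$, equals $\varphi$ on $\mathcal A_{>b}$, and kills $n_k$ for $k\ge b$. Let $T$ be its composition with the mirror-image map at $a=b-L$.

Use Lemma 5(b) to write $\Phi-\mu N$ as $(w_k)$ with $w_k\Omega_\varphi=0$. The norms are bounded uniformly in $\mu$. Let $\sigma$ be the state of a unit vector in the core. By (D), $\sigma\circ T$ is a mixture of states from $\mathcal H_{a,b}$. The hypothesis and translation invariance give

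$$\sum_k\sigma(T(w_k))\ge0.\tag{16}$$

Put $y_k=T(w_k)-1_{[a,b)}(k)\,w_k$. The Schwarz inequality gives $\varphi(T(w_k)^2)\le\varphi(w_k^2)=0$, so $y_k\Omega_\varphi=0$.

Let $r_k$ be the distance from $k$ to $\{a,b\}$. The locality properties of $T$ give $\|y_k\|_{k,6}\le C$ and $\|y_k\|\le C(1+r_k)^{-6}$. Hence $\|y_k\|_{k,3}\le C(1+r_k)^{-3}$. Lemma 5(a) and (16) now yield

$$\sum_{k\in[a,b)}\sigma(w_k)\ge-C\sum_{k,j}(1+r_k)^{-3}(1+|j-k|)^{-2}\sigma(n_j).$$

Sum over $a\in\mathbb Z$. All sums converge absolutely, because $\sum_j\sigma(n_j)<\infty$. The result is $L\sum_k\sigma(w_k)\ge-C_1\sum_j\sigma(n_j)$. ∎

Suppose that (15) fails. By Lemma 8 with $\mu=2C_1/L$, for every large $L$ there is a unit vector $\xi_L\in\mathcal H_{0,L}$ with $\langle\hat\Phi\rangle<\frac{2C_1}L\langle\hat N\rangle$. Both operators kill $\Omega_\varphi$ and preserve parity, so we may take $\xi_L$ homogeneous and orthogonal to $\Omega_\varphi$. Since $\hat N\le L$ on $\mathcal H_{0,L}$,

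$$\gamma\le\langle\xi_L,\hat\Phi\xi_L\rangle<\frac{2C_1}L\langle\xi_L,\hat N\xi_L\rangle\le2C_1.\tag{17}$$

These vectors have bounded energy and a positive density of broken bonds. We use them to construct a second periodic ground state.

Put $\sigma_L=\langle\xi_L,\alpha(\cdot)\xi_L\rangle$. Writing $\xi_L=A\Omega_\varphi$ with $A\in\mathcal D_{0,L}$ and $A^*A=E_{0,L}$, we find

$$\langle\xi_L,\hat\Phi\xi_L\rangle=\sum_k(\sigma_L-\omega)(H_k).$$

The terms with $k\notin[0,L)$ contribute $O(1)$. Indeed, the state of $\xi_L$ equals $\varphi$ on $\mathcal A_{<0}$ and on $\mathcal A_{>L}$, and the $\alpha(H_k)$ are uniformly almost local. So (17) gives

$$\sum_{0\le k<L}(\sigma_L-\omega)(H_k)\le C,\qquad\sum_{0\le k<L}\sigma_L(\alpha^{-1}(n_k))\ge\frac{\gamma L}{2C_1}.$$

Average $\sigma_L$ over translations by the multiples of $\nu$ in $[0,L\ell)$, and let $\sigma$ be a weak-$*$ limit point as $L\to\infty$. It is even and $\nu$-periodic, and its energy density is at most that of $\omega$. Since $\alpha^{-1}(n_0)\ge0$, the second bound gives

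$$\sigma(\alpha^{-1}(n_0))\ge\frac{\gamma\nu}{2C_1\ell}>0=\omega(\alpha^{-1}(n_0)).$$

Thus $\sigma\ne\omega$.

It remains to show that $\sigma$ is a ground state. For spins this is [BR, Thm. 6.2.58]; the following argument also covers fermions. By Lemma 6(a), no even periodic state has lower energy density than $\omega$. Let $A_i$ be finitely many homogeneous local operators with $\sum A_i^*A_i=1$. Then

$$\sum_i\sigma(A_i^*[H,A_i])\ge0,$$

since otherwise applying this operation at widely spaced periodic positions would lower the energy density.

Let $A$ be homogeneous and local. The single unitary $e^{itA^*A}$, with $t\to0$ from both sides, gives $\sigma([H,A^*A])=0$. The pair $tA$, $(1-t^2A^*A)^{1/2}$ then gives $\sigma(A^*[H,A])\ge0$ at order $t^2$. Since $\sigma$ is even, this extends to all local $A$.

So $\sigma$ is a second $\nu$-periodic ground state, contradicting 1. This proves (15) and the theorem. ∎
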